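\documentclass[a4paper]{amsart}
\usepackage{amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\hs}{{\mathcal H}}
\newcommand{\es}{{\mathcal E}}
\newcommand{\gs}{{\mathcal G}}
\newcommand{\ms}{{\mathcal M}}
\newcommand{\sur}{{\mathcal S}}
\newcommand{\us}{{\mathcal U}}
\newcommand{\as}{{\mathcal A}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\title[BRITTLE CRACKS WITH NO SMOOTH FRONT]
{ELASTIC MATERIALS IN WHICH BRITTLE CRACKS \\ HAVE NO SMOOTH FRONT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an open set of constant elasticity tensors in dimension three for
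which, with area as the surface energy, no minimizer of the Griffith energy has
a $C^1$ crack front and no quasi-static evolution advances a regular front. In
these materials a straight front of any orientation and any mode loses
stability at an arbitrarily small fraction of the energy release rate required
by Griffith's criterion.
\end{abstract}
\maketitle

\section{Introduction}

In the theory of brittle fracture put forward by Francfort and Marigo \cite{FM}
in 1998, the crack is selected at each time by minimizing the sum of an elastic
and a surface energy. The theory is meant to complete that of Griffith: it
predicts the crack path, and along a smooth advancing front it should return
the classical equality between energy release rate and toughness \cite{BFM}.
Dal Maso and Toader \cite{DMT} proved existence in anti-planar shear, for
cracks with a bounded number of components, and recovered Griffith's criterion
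at regular tips. Chambolle \cite{Ch} treated planar elasticity, and Giacomini
\cite{Gi} anisotropic and inhomogeneous bodies. In these works the body is a
cylinder and the crack is {\it assumed} to be invariant along its axis. For the
later existence theory, without topological restrictions, see
\cite{FL,DMFT,FS}.
\par
Regularity theory has so far supported the classical picture. For the scalar
Mumford--Shah energy the crack tip is a minimizer \cite{BD}, and so is the
straight front in $\R^3$ \cite{Da}; planar minimizers are now known to be
locally finite unions of $C^1$ arcs \cite{De,OA}. In isotropic planar
elasticity, Labourie, Lemenant and Nahon \cite{LLN} proved that a connected
minimizing crack consists of arcs, triple junctions and opening tips. In
dimension three, for every elasticity tensor, minimizers with a closed crack
exist \cite{CCI,CC} and the crack is uniformly rectifiable \cite{La}. It is
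natural to expect that such a crack is bounded by a front which is smooth at
most of its points, and that this front moves according to Griffith's
criterion.
\par
The purpose of this paper is to show that both expectations are {\it false in
three-dimensional anisotropic elasticity}. We consider the standard energy
\begin{equation}
\label{griffith}
\gs(u,K)=\int_{\Om\setminus K}AEu{:}Eu\,dx+\hs^2(K),\qquad \Om\subseteq\R^3,
\end{equation}
where $Eu$ is the symmetrized gradient and the tensor $A$ is constant and
positive definite. Given $\eps>0$, we find an open set of tensors with the
following properties. A minimizing crack is nowhere a $C^1$ surface ending at a
front, and no blow-up of it is a half-plane. A quasi-static evolution never
advances a regular front, whatever the loading. A straight front can be stable
only if its energy release rate is at most $\eps$, whereas the critical value
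in Griffith's theory is $1$.
\par
The mechanism is as follows. We take a material with three stiff and three soft
strains, chosen so that the vanishing of the stiff strains is a strictly
hyperbolic system with $x_3$ as time. A horizontal crack then acts as a source
of waves. For a suitable direction and polarization, a source concentrated on a
{\it segment} radiates finite energy. By finite speed of propagation, this
source can be replaced by $n$ horizontal discs of radius comparable to $1/n$.
These discs release an amount of energy of order one, while their total area is
of order $1/n$. (In the plane, $n$ cuts of size $1/n$ would have length of
order one.) We deduce that a flat stable crack is barely open near its front,
so that it can be closed at a cost much smaller than its area.
\par
Testing a crack against arbitrary small additions is an idea of Chambolle,
Francfort and Marigo \cite{CFM}. Instabilities of {\it particular} modes are
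known: see \cite{CFM,LLN} for sliding tips and \cite{LKL} for fronts in mode
I+III. Secondary cracks ahead of a tip in layered solids go back to Cook and
Gordon \cite{CG}. Our tensors are close to the degenerate ``trimode'' materials
of Milton and Cherkaev \cite{MC}. We know of no earlier example of an elastic
material in which {\it all} smooth fronts are excluded.
\par
The result has limits. The tensors are strongly anisotropic, and we say nothing
about isotropic bodies. As in \cite{FM,Ch,Gi}, no non-interpenetration
condition is imposed. Moreover we do not determine what replaces the smooth
front; see Remark \ref{limits}.
\par
Section \ref{prel} collects the tools, and Section \ref{main} contains the
statements. The material and the stacks of discs are constructed in Section
\ref{stacks}. In Section \ref{closing} we estimate the cost of closing a flat
crack. Sections \ref{static} and \ref{evol} treat minimizers and evolutions.

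\section{NOTATIONS AND PRELIMINARIES}
\label{prel}

We write $x=(x',x_3)$ and call {\it horizontal} the planes orthogonal to $e_3$.
Balls $B_r(x)$ are open, $B_r=B_r(0)$, and
$a\odot\xi=\frac12(a\otimes\xi+\xi\otimes a)$. The products $\cdot$ and $:$ are
extended bilinearly to complex vectors and matrices. An {\it elasticity tensor}
is a symmetric positive definite linear map $A$ on symmetric $3\times3$
matrices, and $Q(e):=Ae{:}e$. We set $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$;
the inverse transform is $\check f$, and $m(D)$ is the multiplier with symbol
$m$.

\bigskip\noindent
{\it Minimizers and stable pairs.}
A {\it pair} $(u,K)$ in an open set $\Om$ consists of a relatively closed set
$K$ with locally finite $\hs^2$ measure and of
$u\in H^1_{\rm loc}(\Om\setminus K;\R^3)$ such that $Eu$, extended by $0$ on
$K$, belongs to $L^2_{\rm loc}(\Om)$. Its stress is $\sigma=AEu$. A {\it
competitor} in a ball $B\Subset\Om$ is a pair $(v,H)$ which agrees with $(u,K)$
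outside a compact subset of $B$. We call $(u,K)$ a {\it local minimizer} if
\begin{equation}
\label{min}
\int_BQ(Eu)+\hs^2(K\cap B)\le\int_BQ(Ev)+\hs^2(H\cap B)
\end{equation}
for all such $B$ and $(v,H)$. We call it {\it stable} if (\ref{min}) holds
whenever in addition $K\subseteq H$. Both notions are preserved by the {\it
rescaling}
$$
(u,K)\mapsto\bigl(r^{-1/2}u(x+r\,\cdot),\,(K-x)/r\bigr).
$$

\bigskip\noindent
{\it The energy of a prescribed jump.}
For $\xi\in\R^3\setminus\{0\}$ and a symmetric matrix $B$, let $a(\xi,B)$ be
the minimizer of $a\mapsto Q(B-a\odot\xi)$. It is linear in $B$, and it is
smooth, rational and homogeneous of degree $-1$ in $\xi$. Put
$$
\Gamma(\xi)B:=A\bigl(B-a(\xi,B)\odot\xi\bigr).
$$
The operator $\Gamma(\xi)$ is symmetric, is even and $0$-homogeneous in $\xi$,
and satisfies
$$
\Gamma(\xi)(a\odot\xi)=0,\qquad(\Gamma(\xi)B)\xi=0,\qquad
\Gamma(\xi)B{:}B=\min_aQ(B-a\odot\xi).
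$$
For $e\in L^2(\R^3)$ we have $\Gamma(D)e=A(e-Ez)$, where $Ez$ is the projection
of $e$, for the norm $(\int Q)^{1/2}$, on the closure of
$\{E\phi:\phi\in C^\infty_c\}$.
\par
Let $w$ have compact support and be of class $H^1$ in the complement of
finitely many planes $P_j$ with unit normal $\nu$. Let $\beta_j=w^+-w^-$ be its
jumps, with $\nu$ pointing to the $+$ side. The distributional symmetrized
gradient of $w$ is $Ew+B$, where $B=\sum_j(\beta_j\odot\nu)\hs^2|_{P_j}$. Hence
$\Gamma\widehat{Ew}=-\Gamma\hat B$, and
\begin{equation}
\label{inf}
\inf\int Q(Ew)=(2\pi)^{-3}\int\Gamma\hat B{:}\overline{\hat B}\,d\xi,
\end{equation}
where the infimum is over all such $w$ with the given jumps.

\bigskip\noindent
{\it Jumps on a single plane.}
Let $|\nu|=1$ and $P=\nu^\perp$, and write $\xi=\eta+\tau\nu$ with $\eta\in P$.
Define a real symmetric matrix $M_\nu(\eta)\ge0$ by
$$
M_\nu(\eta)c\cdot c=\frac1{2\pi}\int_\R
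\Gamma(\eta+\tau\nu)(c\odot\nu){:}(c\odot\nu)\,d\tau .
$$
The integrand equals $\tau^{-2}\Gamma(\xi)(c\odot\eta){:}(c\odot\eta)$.
Therefore $M_\nu$ is smooth, even and $1$-homogeneous on $P\setminus\{0\}$, and
its $C^2$ norm on the unit circle, denoted by $\|M_\nu\|$, depends continuously
on $A$ and $\nu$. For a jump $\beta$ on $P$, the infimum (\ref{inf}) equals
$\ms(\beta,\beta)$, where
$\ms(b,\beta)=(2\pi)^{-2}\int M_\nu\hat b\cdot\overline{\hat\beta}$. We have
\begin{equation}
\label{kernel}
\begin{gathered}
\ms(b,\beta)=\int_P\int_PJ(x-y)\,(b(x)-b(y))\cdot(\beta(x)-\beta(y))\,dx\,dy,\\
|J(x)|\le\|M_\nu\|\,|x|^{-3},
\end{gathered}
\end{equation}
with $J$ even and symmetric. Indeed,
$M_\nu(\eta)=\int_{S^1}|\eta\cdot e|\,m(e)\,de$ with
$m(e)=\frac14(M_\nu''+M_\nu)(e^\perp)$, the derivatives being angular, and
$\pi|\eta\cdot e|=\int_0^\infty|e^{ir\eta\cdot e}-1|^2r^{-2}dr$. So one can
take $J(re)=m(e)/(\pi r^3)$.
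\par
We denote by $[b]$ the H\"older seminorm of exponent $1/2$ on $P$. Formula
(\ref{kernel}) defines $\ms(b,\beta)$ also when $b\in H^{1/2}_{\rm loc}$,
$[b]<\infty$, and $\beta\in H^{1/2}$ has compact support.

\bigskip\noindent
{\it Dyadic decomposition.}
A {\it dyadic cut-off} is a radial function
$\omega\in C_c^\infty(\R^3\setminus\{0\})$ with
$\sum_{j\in\mathbb Z}\omega(2^{-j}\eta)=1$ for $\eta\ne0$. Its support can be
taken in an arbitrarily small ball about $0$. If $[b]<\infty$, the
Littlewood--Paley description of H\"older spaces (see \cite[Chapter 2]{BCD})
gives
\begin{equation}
\label{LP}
[b]\le c_\omega\sup_j2^{j/2}\|\omega(2^{-j}D)b\|_{L^\infty(P)} .
\end{equation}

\section{THE MAIN RESULTS}
\label{main}

Fix $\eps\in\,]0,1[$. We shall construct a {\it non-empty open set $\as_\eps$
of elasticity tensors} for which the four theorems below hold. It contains
tensors with trigonal symmetry, given by (\ref{material}) and (\ref{stretch}).

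\begin{theorem}
\label{main1}
Let $A\in\as_\eps$ and let $(u,K)$ be a local minimizer in $\Om\subseteq\R^3$.
\begin{itemize}
\item[(a)] Let $U\subseteq\Om$ be open, and let $\Sigma\subseteq U$ be a
connected embedded $C^1$ surface without boundary such that
$K\cap U\subseteq\Sigma$. Then either $\hs^2(K\cap U)=0$ or $K\cap U=\Sigma$.
\item[(b)] There are no $x_n\to x_0\in\Om$ and $r_n\to0$ such that
$(K-x_n)/r_n$ converges to a half-plane, both locally in the Hausdorff sense
and in the sense of weak convergence of the area measures.
\end{itemize}
\end{theorem}

Part (a) excludes every front which lies on a $C^1$ surface containing the
crack, however irregular the front itself may be. In particular a cylindrical
crack $K'\times\R$ is never minimizing if $K'$ has a regular tip.
\par
A {\it straight front} is a pair $(u,K)$ in $\R^3$ of the following form. The
crack is $K=\{x\cdot\nu=0,\ x\cdot p\le0\}$, with $\nu,p$ orthonormal. The
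displacement $u$ is positively homogeneous of degree $1/2$, invariant along the
edge of $K$, and in equilibrium with traction-free faces. These are the
classical singular fields, with any mixture of the three modes. If $b$ is the
jump of $u$, the {\it energy release rate} is given by Irwin's closure integral
\cite{Ir}
$$
G=\int_0^1\sigma(sp)\nu\cdot b((s-1)p)\,ds .
$$
With the normalization (\ref{griffith}), Griffith's criterion for propagation
is $G=1$.

\begin{theorem}
\label{main2}
Let $A\in\as_\eps$. Every stable straight front satisfies $G\le\eps$.
\end{theorem}

Now let $\Om$ be bounded and Lipschitz, let $\partial_D\Om$ be relatively open
in $\partial\Om$, and let $g\in AC([0,1];H^1(\Om;\R^3))$. A {\it quasi-static
evolution} is a family $(u(t),K(t))$, with $K(t)\subseteq\overline\Om$ compact,
$\gs(u(t),K(t))<\infty$ and $u(t)=g(t)$ on $\partial_D\Om\setminus K(t)$, such
that
\begin{itemize}
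\item[(E1)] $K(s)\subseteq K(t)$ for $s\le t$;
\item[(E2)] $\gs(u(t),K(t))\le\gs(v,H)$ whenever $H\supseteq K(t)$ is compact
in $\overline\Om$ and $v=g(t)$ on $\partial_D\Om\setminus H$;
\item[(E3)] $t\mapsto\gs(u(t),K(t))$ is absolutely continuous, with derivative
$2\int_\Om AEu(t){:}E\dot g(t)$ for a.e.\ $t$.
\end{itemize}
We say that the evolution {\it advances a regular front} if there are an open
set $U\subseteq\Om$, an embedded $C^1$ surface $\Sigma\subseteq U$, a function
$f\in C^1(\Sigma)$ without critical points, and a non-empty open interval
$I\subseteq f(\Sigma)\cap[0,1]$ such that
$$
K(t)\cap U=\{x\in\Sigma:f(x)\le t\}\qquad\mbox{for all }t\in I .
$$

\begin{theorem}
\label{main3}
Let $A\in\as_\eps$. No quasi-static evolution advances a regular front.
\end{theorem}

The last result concerns a body which can break only along horizontal planes.
We call $(u,K)$ a {\it cleavage minimizer} if $K$ is contained in countably
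many horizontal planes and (\ref{min}) holds for all competitors with the same
property.

\begin{theorem}
\label{main4}
Let $A\in\as_\eps$, let $(u,K)$ be a cleavage minimizer, and let $P$ be a
horizontal plane. Suppose that every neighbourhood of $x_0\in P\cap\Om$ meets
both $P\cap K$ and $P\setminus K$ in positive area. Then every neighbourhood of
$x_0$ meets infinitely many connected components of $K$.
\end{theorem}

\begin{remark}
\label{limits}
{\rm For the energy (\ref{griffith}) itself we do not prove that a front splits
into infinitely many pieces. Theorem \ref{main1} excludes a piecewise smooth
crack as soon as one of its faces has a free edge. It does not exclude a
complex all of whose edges are junctions of several faces.}
\end{remark}

\section{STACKS OF SMALL CRACKS}
\label{stacks}

A {\it stack} is a finite sum $g=\sum_jg_j(x')\,\delta(x_3-z_j)$, with distinct
heights $z_j$ and $g_j\in C_c^\infty(\R^2;\R^3)$. Its {\it area} $|g|$ is the
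sum of the areas of the supports of the $g_j$. A compactly supported field $w$
{\it opens} $g$ if it is of class $H^1$ off the planes $\{x_3=z_j\}$ and has
the jumps $g_j$ on them. Let $\es(g)$ be the corresponding infimum (\ref{inf}).
\par
If $(u,K)$ is stable, we can add the supports of the $g_j$ to $K$ and compare
$u$ with $u+tw$ for all $t\in\R$. This gives
\begin{equation}
\label{stab}
\Bigl(\int\sigma{:}Ew\Bigr)^2\le|g|\int Q(Ew)
\qquad\mbox{whenever $w$ opens $g$},
\end{equation}
for $w$ supported in a ball compactly contained in the domain. The case $g=0$
says that ${\rm div}\,\sigma=0$.
\par
A {\it flat field with normal $\nu$} is a function $u$, of class $H^1$ in
$B_R\setminus P$ for every $R$, where $P=\nu^\perp$, which satisfies
(\ref{stab}) in $\R^3$ and
\begin{equation}
\label{morrey}
\sup_{x,r}\ r^{-2}\int_{B_r(x)\setminus P}|\nabla u|^2<\infty .
\end{equation}
By Morrey's lemma, $u$ is H\"older continuous of exponent $1/2$ on each side of
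$P$, so its jump $b$ satisfies $[b]<\infty$. We set
$$
N(\nu):=\sup\{[b]:u\mbox{ is a flat field with normal }\nu\},
\qquad\kappa(\nu):=\|M_\nu\|\,N(\nu)^2 .
$$
These quantities are even in $\nu$. The following estimate is the core of the
paper.

\begin{theorem}
\label{core}
For every $\eps_0>0$ there are a non-empty open set $\us$ of elasticity tensors
and constants $\theta_0,C_0>0$ such that, for all $A\in\us$ and all unit
vectors $\nu$,
$$
\kappa(\nu)\le C_0,\qquad\mbox{and}\qquad
\kappa(\nu)\le\eps_0\quad\mbox{if }|\nu'|\le\theta_0 .
$$
\end{theorem}

We first show how stacks control the jump. Define the matrix $\Gamma_\nu(\xi)$
by $\Gamma_\nu(\xi)c=(\Gamma(\xi)(c\odot e_3))\nu$. For a stack $g$ and
$\rho\in C_c^\infty(\R)$ put
$$
\Psi_{g,\rho}(\eta)=\frac1{2\pi}\int_\R\rho(\tau)\,\Gamma_\nu(\eta+\tau\nu)\,
\overline{\hat g(\eta+\tau\nu)}\,d\tau,\qquad\eta\in P\setminus\{0\}.
$$

\begin{lemma}
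\label{test}
Let $\omega$ be a dyadic cut-off. Suppose that the vectors
$\Psi_i=\Psi_{g^i,\rho^i}$, $i=1,\dots,m$, span $\C^3$ at every point of
$P\cap\supp\omega$. Then
$$
N(\nu)^2\le c\,\max_i|g^i|\,\es(g^i).
$$
The constant $c$ depends only on $m$, $\omega$ and the $\rho^i$, and on an
upper bound for the $C^2$ norms of the $\Psi_i$ and a positive lower bound for
$\det\sum_i\overline{\Psi_i}\otimes\Psi_i$ on $P\cap\supp\omega$.
\end{lemma}

\begin{proof}
Let $u$ be a flat field. It is a tempered distribution,
$\hat\sigma=A(i\hat u\odot\xi-\hat b(\eta)\odot\nu)$, and $\hat\sigma\xi=0$.
Hence $\hat\sigma=-\Gamma(\xi)(\hat b(\eta)\odot\nu)$ in $\R^3\setminus\{0\}$.
\par
Let $w$ open a stack $g$, and set $F(x)=\int\sigma(x+y){:}Ew(y)\,dy$. This
continuous function depends on $g$ but not on $w$, because
${\rm div}\,\sigma=0$. Applying (\ref{stab}) to the translates of $g$ we obtain
$\|F\|_\infty^2\le|g|\es(g)$. Since $\Gamma$ is symmetric and
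$\Gamma\widehat{Ew}=-\Gamma(\hat g\odot e_3)$,
$$
\hat F=\hat\sigma{:}\overline{\widehat{Ew}}
=\hat b(\eta)\cdot\Gamma_\nu(\xi)\overline{\hat g(\xi)}
\qquad\mbox{in }\R^3\setminus\{0\}.
$$
Therefore the function $f(y)=\int F(y-s\nu)\check\rho(s)\,ds$, $y\in P$,
satisfies
$$
\|f\|_\infty^2\le\|\check\rho\|_1^2\,|g|\,\es(g),\qquad
\hat f=\hat b\cdot\Psi_{g,\rho}\quad\mbox{in }P\setminus\{0\}.
$$
Let $f_i$ correspond to $(g^i,\rho^i)$, and let
$\Theta_i=\omega\,(\sum_l\overline{\Psi_l}\otimes\Psi_l)^{-1}\overline{\Psi_i}$.
Then $\omega(D)b=\sum_i\check\Theta_i*f_i$, and
$\|\check\Theta_i\|_{L^1(P)}\le c\|\Theta_i\|_{H^2(P)}$. This bounds
$\|\omega(D)b\|_\infty$. The same bound holds for all rescalings of $u$, which
are again flat fields, and (\ref{LP}) concludes the proof.
\end{proof}

We now define the material. For $\xi\in\C^3$ let
$$
S(\xi)=\begin{pmatrix}
\xi_3+\xi_1&-\xi_2&\xi_1\\
-\xi_2&\xi_3-\xi_1&\xi_2\\
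\xi_1&\xi_2&\xi_3
\end{pmatrix}.
$$
This is the Hessian of the cubic form
$\frac16(\xi_3^3+3\xi_3(\xi_1^2+\xi_2^2)+\xi_1^3-3\xi_1\xi_2^2)$. Consequently
$S(\xi)a\cdot v$ is symmetric in $\xi,a,v$, and $S(O\xi)=OS(\xi)O^T$ for the
rotation $O$ of angle $2\pi/3$ about $e_3$. For a symmetric matrix $e$ define
the vector $Le$ by $Le\cdot v=S(v){:}e$. Then $L(a\odot\xi)=S(\xi)a$, and
$L(a\odot e_3)=a$. For $\delta>0$ we set
\begin{equation}
\label{material}
A_\delta e=\delta^{-1}S(Le)+\delta e,\qquad
Q_\delta(e)=\delta^{-1}|Le|^2+\delta|e|^2 .
\end{equation}
The next lemma says that horizontal cracks detect a jump on any plane.

\begin{lemma}
\label{span}
Let $A=A_\delta$. For every unit vector $\nu$ and every
$\eta\in\nu^\perp\setminus\{0\}$, the vectors $\Gamma_\nu(\eta+\tau\nu)c$, with
$\tau\in\R$ and $c\in\R^3$, span $\R^3$.
\end{lemma}

\begin{proof}
Suppose that $b\neq0$ is orthogonal to all of them. Let $\xi=\eta+\tau\nu$ and
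$a(\tau)=a(\xi,b\odot\nu)$. The matrix $A_\delta(b\odot\nu-a(\tau)\odot\xi)$
annihilates $\xi$ and $e_3$ for real $\tau$, hence identically as a rational
function of $\tau$. We have $\tau a(\tau)\to b$ as $\tau\to\infty$, so $a$ has
a pole $\tau_0$, which is not real. Let $a_0\ne0$ be the leading Laurent
coefficient at $\tau_0$, and put $\zeta=\eta+\tau_0\nu$ and $e=a_0\odot\zeta$.
Then $A_\delta e\ne0$ annihilates $\zeta$ and $e_3$. The real and imaginary
parts of $\zeta$ are independent, so $n=(-\zeta_2,\zeta_1,0)\ne0$. After
multiplying $a_0$ by a constant we therefore have $A_\delta e=n\otimes n$.
\par
Put $v=\delta^{-1}Le$. Since $L(S(v))={\rm diag}(4,4,3)\,v$, we get
$$
\delta e=n\otimes n-S(v),\qquad
v=\Bigl(\frac{n_1^2-n_2^2}{4+\delta^2},\ \frac{-2n_1n_2}{4+\delta^2},\
\frac{n\cdot n}{3+\delta^2}\Bigr).
$$
From $\zeta\cdot n=0$ it follows that
$$
0=\delta\,en\cdot n=(n\cdot n)^2
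\Bigl(1-\frac1{4+\delta^2}-\frac1{3+\delta^2}\Bigr).
$$
Thus $n\cdot n=0$, and after rescaling $n$ and $e$ we may assume
$n=(1,\pm i,0)$. Then $v=\gamma\bar n$ with $\gamma=2/(4+\delta^2)$, and
$S(\bar n)=n\otimes n+2\bar n\odot e_3$. Hence
$$
\delta e=(1-\gamma)\,n\otimes n-2\gamma\,\bar n\odot e_3 .
$$
This matrix has rank three, because $n,\bar n,e_3$ is a basis of $\C^3$. But
$a_0\odot\zeta$ has rank at most two, a contradiction.
\end{proof}

We turn to the limit $\delta\to0$. A direct computation gives
\begin{equation}
\label{det}
\det S(\xi)=\xi_3^3-2(\xi_1^2+\xi_2^2)\xi_3+\xi_1^3-3\xi_1\xi_2^2 .
\end{equation}
For $\xi=(\cos\vartheta,\sin\vartheta,\tau)$ this is
$\tau^3-2\tau+\cos3\vartheta$, which has three distinct real roots in
$]-2,2[$. So for $\eta\in\R^2\setminus\{0\}$ there are three smooth
$1$-homogeneous roots $\tau_\alpha(\eta)$, $\alpha=1,2,3$. Let
$\xi^\alpha=(\eta,\tau_\alpha)$, and let $r_\alpha$ be a unit vector in the
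kernel of $S(\xi^\alpha)$. The $r_\alpha$ form an orthonormal basis of
eigenvectors of $S(\eta,0)$, with eigenvalues $-\tau_\alpha$. The third row of
$S$ shows that $r_\alpha\cdot\xi^\alpha=0$. Put $m_\alpha=|\xi^\alpha|/\sqrt8$.

\begin{lemma}
\label{limit}
Let $A=A_\delta$ and $\nu=e_3$. Fix a stack $g$ and $\rho\in C_c^\infty(\R)$.
As $\delta\to0$,
$$
M_{e_3}\to M_0:=\sum_\alpha m_\alpha\,r_\alpha\otimes r_\alpha,\qquad
\Psi_{g,\rho}\to\sum_\alpha\rho(\tau_\alpha)\,m_\alpha\,
\overline{r_\alpha\cdot\hat g(\xi^\alpha)}\;r_\alpha
$$
in $C^\infty_{\rm loc}(\R^2\setminus\{0\})$, and
$$
\es(g)\to\es_0(g):=(2\pi)^{-2}\sum_\alpha\int_{\R^2}
m_\alpha\,|r_\alpha\cdot\hat g(\xi^\alpha)|^2\,d\eta .
$$
\end{lemma}

\begin{proof}
We compute
$T_\delta(\eta,z)=\frac1{2\pi}\int e^{i\tau z}\,\Gamma_{e_3}(\eta,\tau)\,d\tau$
by residues, as in Stroh's formalism \cite{St}. We have
$$
\delta\,\Gamma_{e_3}(\xi)c\cdot c=\min_a\,
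\bigl\{|c-S(\xi)a|^2+\delta^2|c\odot e_3-a\odot\xi|^2\bigr\}.
$$
So $\delta\,\Gamma_{e_3}$ is a constant matrix minus $Y^TX^{-1}Y$, where
$$
Xa=S(\xi)^2a+\delta^2(a\odot\xi)\xi,\qquad
Yc=S(\xi)c+\delta^2(c\odot e_3)\xi .
$$
Let $|\eta|=1$. We solve $Xa=0$ in the form $\xi=\xi^\alpha+\delta se_3$,
$a=r_\alpha+\delta^2a'$, with $s\in\C$ and $a'\cdot r_\alpha=0$. After division
by $\delta^2$ the equation reads
$$
s^2r_\alpha+(S(\xi^\alpha)+\delta sI)^2a'+(a\odot\xi)\xi=0 .
$$
For $\delta=0$ it has the solution $s=i|\xi^\alpha|/\sqrt2$, $a'=0$. At this
point the differential
$(\dot s,\dot a')\mapsto2s\dot s\,r_\alpha+S(\xi^\alpha)^2\dot a'$ is
invertible. The implicit function theorem gives solutions $s_\alpha,a_\alpha$
which are smooth in $(\delta,\eta)$ up to $\delta=0$; the local choice of sign
of $r_\alpha$ plays no role.
\par
For small $\delta>0$, the numbers $\tau_\alpha+\delta s_\alpha$ lie in the
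upper half-plane. With their conjugates they are six distinct roots of the
sextic $\tau\mapsto\det X$, so all its roots are simple. At
$\tau_\alpha+\delta s_\alpha$ the residue of $X^{-1}$ is
$a_\alpha\otimes a_\alpha/(\partial_\tau X\,a_\alpha\cdot a_\alpha)$, and
$$
Y^Ta_\alpha=\delta\,(s_\alpha r_\alpha+O(\delta)),\qquad
\partial_\tau X\,a_\alpha\cdot a_\alpha=\delta\,(2s_\alpha+O(\delta)).
$$
Here $O(\delta)$ stands for $\delta$ times a smooth function of
$(\delta,\eta)$. Since $\Gamma_{e_3}=O(\tau^{-2})$, the residue theorem gives,
for $z\ge0$,
$$
T_\delta(\eta,z)=\sum_\alpha e^{i(\tau_\alpha+\delta s_\alpha)z}
\bigl(m_\alpha\,r_\alpha\otimes r_\alpha+O(\delta)\bigr).
$$
Moreover $T_\delta(\eta,-z)=\overline{T_\delta(\eta,z)}$ and
$T_\delta(r\eta,z)=rT_\delta(\eta,rz)$ for $r>0$. Hence, for all $\eta\ne0$ and
$z\in\R$,
$$
T_\delta(\eta,z)\to\sum_\alpha e^{i\tau_\alpha z}m_\alpha\,
r_\alpha\otimes r_\alpha,\qquad|T_\delta(\eta,z)|\le c|\eta| .
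$$
The derivatives in $\eta$ converge as well. They are bounded by polynomials in
$z$, uniformly in $\delta$ and locally uniformly in $\eta$. The lemma follows
by dominated convergence from $M_{e_3}=T_\delta(\cdot,0)$ and from
$$
\Psi_{g,\rho}=\sum_j\bigl(\check\rho*T_\delta(\eta,\cdot)\bigr)(z_j)\,
\overline{\hat g_j},\qquad
\es(g)=\frac1{4\pi^2}\sum_{j,l}\int T_\delta(\eta,z_l-z_j)\,
\hat g_j\cdot\overline{\hat g_l}\,d\eta .
$$
\end{proof}

We can now construct stacks with vanishing area and bounded limit energy. Fix
nonnegative functions $h\in C_c^\infty(]0,1[)$ and
$\chi\in C_c^\infty(\{|x'|<1\})$, both with integral one, and set
$$
\ell=(1,0,-1),\qquad t=(-2/3,\,0,\,1).
$$

\begin{lemma}
\label{needle}
For every integer $n\ge1$ there is a stack $g$ such that
\begin{equation}
\label{symbol}
r_\alpha\cdot\hat g(\xi^\alpha)=(r_\alpha\cdot\ell)\,
\hat h(\xi^\alpha\cdot t)\,\hat\chi(\eta/n)
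\qquad(\eta\ne0,\ \alpha=1,2,3),
\end{equation}
$|g|\le16\pi/n$, and $\es_0(g)\le c$, with $c$ independent of $n$.
\end{lemma}

\begin{proof}
Consider the source $V(x',z)=\ell\,h(z)\,n^2\chi(n(x'-zt'))$, which is
supported in a thin tube of direction $t$. Its Fourier transform is
$\ell\,\hat h(\xi\cdot t)\hat\chi(\xi'/n)$. We transport it to the planes of
height $z_j=j/n$, $0\le j<n$, by Duhamel's formula:
$$
g_j=\int_{z_j}^{z_{j+1}}e^{i(z-z_j)S(D',0)}\,V(\cdot,z)\,dz ,
$$
where $D'$ acts in $x'$. The operator $e^{isS(D',0)}$ is the propagator of a
real symmetric hyperbolic system whose speed of propagation is at most $2$. So
$g_j$ is real, smooth and supported in the disc of centre $z_jt'$ and radius
$4/n$. This gives $|g|\le16\pi/n$. Since
$r_\alpha\cdot e^{isS(\eta,0)}c=e^{-is\tau_\alpha}r_\alpha\cdot c$, we have
$r_\alpha\cdot\hat g(\xi^\alpha)=r_\alpha\cdot\hat V(\xi^\alpha)$, which is
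(\ref{symbol}).
\par
We claim that
\begin{equation}
\label{null}
|r_\alpha\cdot\ell|\le c\,(\xi^\alpha\cdot t)^2/|\eta|^2 .
\end{equation}
By homogeneity assume $|\eta|=1$. Write $\xi^\alpha=(x,y,z)$,
$r_\alpha=(a_1,a_2,a_3)$ and $q=\xi^\alpha\cdot t=z-\frac23x$. Substituting
$z=\frac23x+q$ in (\ref{det}) we find
$$
0=-x\Bigl(\frac1{27}x^2+\frac{13}3y^2\Bigr)+O(|q|).
$$
Hence $|x|+|z|\le c|q|$. The second and third rows of
$S(\xi^\alpha)r_\alpha=0$ are $y(a_1-a_3)=(z-x)a_2$ and $ya_2=-xa_1-za_3$.
Therefore
$$
y^2\,r_\alpha\cdot\ell=(x-z)(xa_1+za_3).
$$
As $y^2=1-x^2$, we obtain $|r_\alpha\cdot\ell|\le c(x^2+z^2)$, and (\ref{null})
follows.
\par
Finally, $q^2\hat h(q)$ is bounded, $|\hat h|\le1$, $|\hat\chi|\le1$ and
$m_\alpha\le|\eta|$. By (\ref{symbol}) and (\ref{null}), the integrand of
$\es_0(g)$ is at most $c\min\{|\eta|,|\eta|^{-3}\}$, which is integrable in
$\R^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
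For $i=1,2,3$ let $\ell_i=O^i\ell$ and $t_i=O^it$. By the symmetry of $S$,
Lemma \ref{needle} holds for each couple $(\ell_i,t_i)$; call $g^i$ the
resulting stacks. The vectors $\ell_1,\ell_2,\ell_3$ are linearly independent.
Fix $\rho$ equal to $1$ on $[-2,2]$. By Lemma \ref{limit} and (\ref{symbol}),
as $\delta\to0$ the function $\Psi_{g^i,\rho}$ converges on $\{0<|\eta|<1\}$ to
$M_0Z_i$, where
$$
Z_i(\eta)=\sum_\alpha(r_\alpha\cdot\ell_i)\,
\overline{\hat h(\xi^\alpha\cdot t_i)\hat\chi(\eta/n)}\;r_\alpha
=\ell_i+O(|\eta|)
$$
uniformly in $n$. Choose a dyadic cut-off $\omega$, independent of $n$,
supported so close to $0$ that
$|\det(Z_1,Z_2,Z_3)|\ge\frac12|\det(\ell_1,\ell_2,\ell_3)|$ on its support.
There $M_0$ is invertible, and the $C^2$ norms of $M_0Z_i$ are bounded
independently of $n$.
\par
Thus, for each $n$ and all sufficiently small $\delta$, Lemma \ref{test}
applies to $(A_\delta,e_3)$ with a constant independent of $n$, and $\es(g^i)$
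and $\|M_{e_3}\|$ are bounded independently of $n$. Once $n$ and $\delta$ are
fixed, $\es(g^i)$, $\|M_\nu\|$ and the functions $\Psi_{g^i,\rho}$ (in the
$C^2$ norm, nearby planes being identified by small rotations) depend
continuously on $(A,\nu)$. Therefore
$$
\kappa(\nu)\le c/n\qquad\mbox{for $(A,\nu)$ near $(A_\delta,\pm e_3)$},
$$
with $c$ independent of $n$. We fix $n$ such that $c/n\le\eps_0$, and then we
fix $\delta$.
\par
It remains to bound $\kappa$ for the other normals. Let $\nu$ be a unit vector
and $\eta\in\nu^\perp\cap\supp\omega$. Given $\tau$ and $c\in\R^3$, take a
stack $g$ with the single layer $c\,\chi(x'/s)$ at height $0$, with $s$ so
small that $\hat g(\eta+\tau\nu)$ is a non-zero multiple of $c$. If $\rho$
approximates the Dirac mass at $\tau$, then $\Psi_{g,\rho}(\eta)$ approximates
a non-zero multiple of $\Gamma_\nu(\eta+\tau\nu)c$. By Lemma \ref{span}, three
vectors of this kind span $\C^3$ at $\eta$, hence near $\eta$. By compactness,
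finitely many of them satisfy the hypothesis of Lemma \ref{test}. By continuity
$\kappa$ is then bounded in a neighbourhood of $(A_\delta,\nu)$. Covering the
unit sphere by finitely many neighbourhoods, we obtain $C_0$ and a
neighbourhood $\us$ of $A_\delta$ as required.
\end{proof}

\section{CLOSING A FLAT CRACK}
\label{closing}

In this section $A$ is any elasticity tensor and $P=\nu^\perp$. We show that
$\kappa(\nu)$ bounds the cost of closing a flat crack near its front. We begin
with a reciprocity formula.

\begin{lemma}
\label{recip}
Let $u$ be a flat field with jump $b$. Let $w\in H^1(\R^3\setminus P;\R^3)$
have compact support and jump $\beta$. Then $\int\sigma{:}Ew=\ms(b,\beta)$.
\end{lemma}

\begin{proof}
Adding a constant on each side of $P$, we may assume $|u(x)|\le c|x|^{1/2}$.
Let $u_R=\phi(\cdot/R)u$, where $\phi\in C_c^\infty(B_2)$ equals $1$ on $B_1$,
and let $b_R$ be its jump. Then $\|Eu_R\|_2\le cR$. Put
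$\sigma_R=\Gamma(D)Eu_R=A(Eu_R-Ez_R)$. By Plancherel's formula and
(\ref{kernel}),
$$
\int\sigma_R{:}Ew=\ms(b_R,\beta)\to\ms(b,\beta)\qquad\mbox{as }R\to\infty .
$$
In $B_R$ the field $AEz_R=\sigma-\sigma_R$ is divergence free, and
$\|Ez_R\|_2\le cR$. Interior estimates for the system of elasticity give
$|Ez_R|\le cR^{-1/2}$ in $B_{R/2}$. Hence
$\int\sigma_R{:}Ew\to\int\sigma{:}Ew$.
\end{proof}

\begin{proposition}
\label{close}
Let $(u_n,K_n)$ be pairs in balls $B_{R_n}$, $R_n\to\infty$, which satisfy
(\ref{stab}). Assume that
\begin{itemize}
\item[(i)] $\int_{B_r(x)}|Eu_n|^2\le Cr^2$ for all $B_r(x)\subseteq B_{R_n}$,
with $C$ independent of $n$;
\item[(ii)] $\sup\{|x\cdot\nu|:x\in K_n\cap B_R\}\to0$ for every $R$;
\item[(iii)] for every unit vector $\xi$ with $\xi\cdot\nu\ge9/10$ and all
large $n$, the set of $y\in P\cap B_1$ such that the line $y+\R\xi$ misses
$K_n\cap B_1$ has area at least $1$.
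\end{itemize}
Let $\lambda\in\,]0,1[$. Then, along a subsequence, there are competitors
$(v_n,H_n)$ in a fixed ball $B_R$ such that
$$
H_n\subseteq(K_n\setminus B_1)\cup\{x\in P:1\le|x|\le1+\lambda\}\cup W_n,
\qquad\hs^2(W_n)\to0,
$$
$$
\limsup_n\int_{B_R}\bigl(Q(Ev_n)-Q(Eu_n)\bigr)\le c_\lambda\kappa(\nu)+\lambda .
$$
The constant $c_\lambda$ depends only on $\lambda$. If $K_n\subseteq P$ for all
$n$, one can take $W_n=\emptyset$.
\end{proposition}

\begin{proof}
We pass to subsequences without relabelling.

\smallskip\noindent
{\it Step 1: the limit field.}
By (ii) there are $h_n\to0$ such that, for each $R$ and all large $n$,
$K_n\cap B_R\subseteq\{|x\cdot\nu|<h_n\}$. By (i) and Korn's inequality there
are infinitesimal rigid motions $a_n^\pm$ such that $u_n-a_n^\pm$ is bounded in
$H^1(B_R\cap\{\pm x\cdot\nu>h_n\})$ for every $R$. These functions converge
weakly, locally in the two half-spaces, to a function $u$ which belongs to
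$H^1(B_R\setminus P)$ for every $R$. The slabs have locally vanishing volume,
so $Eu_n\rightharpoonup Eu$ in $L^2_{\rm loc}(\R^3)$. Hence $u$ satisfies
(\ref{stab}) and the bound in (i).
\par
By Korn's inequality, the means of the skew part of $\nabla u$ over the
intersections of a half-space with $B_r(x)$ and with $B_{2r}(x)$, for $x$ in
its closure, differ by $O(r^{-1/2})$. As $r\to\infty$ they therefore converge,
at this rate, to a limit independent of $x$. After adding fixed rigid motions
to $a_n^\pm$, we may assume that this limit is zero and that the two traces of
$u$ vanish at $0$. Then (\ref{morrey}) holds. So $u$ is a flat field, and its
jump satisfies
$$
b(0)=0,\qquad[b]\le N:=N(\nu).
$$
By the pigeonhole principle we can replace $h_n$ by a number
$2^kh_n\le\sqrt{h_n}$, $k\ge0$, in such a way that the $H^1$ norm of
$u_n-a_n^\pm$ in $B_3\cap\{h_n<\pm x\cdot\nu<2h_n\}$ tends to $0$. Extend
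$u_n-a_n^\pm$ to $\{0<\pm x\cdot\nu<h_n\}$ by even reflection of each component
across $\{\pm x\cdot\nu=h_n\}$, and call the result $\tilde u_n$. Then
$\tilde u_n\rightharpoonup u$ in $H^1(B_2\setminus P)$, and the $H^1$ norm of
$\tilde u_n$ in $B_2\cap\{0<|x\cdot\nu|<h_n\}$ tends to $0$.

\smallskip\noindent
{\it Step 2: the rigid part of the jump.}
Let $d_n$ be the restriction of $a_n^+-a_n^-$ to $P$. We estimate it by slicing
along lines which avoid the crack, a standard device (compare \cite{La}). Fix
$\xi$ as in (iii). For $y\in P$ let $y^\pm$ be the points where $y+\R\xi$ meets
$\{x\cdot\nu=\pm h_n\}$. For large $n$ there is a set $D_n\subseteq P\cap B_1$
of area at least $1/2$ on which the segment $[y^-,y^+]$ lies in
$B_1\setminus K_n$. For $y\in D_n$,
$$
|(u_n(y^+)-u_n(y^-))\cdot\xi|\le\int_{[y^-,y^+]}|Eu_n|\,d\hs^1,
$$
and the right-hand side tends to $0$ in $L^2(D_n)$. We also have
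$a_n^\pm(y^\pm)\cdot\xi=a_n^\pm(y)\cdot\xi$. By compactness of traces,
$\tilde u_n(y^+)-\tilde u_n(y^-)\to b(y)$ in $L^2(P\cap B_1)$. Hence
$\|(d_n+b)\cdot\xi\|_{L^2(D_n)}\to0$.
\par
The supremum of an affine function on the unit disc is at most an absolute
constant times its $L^2$ norm on any subset of area at least $1/2$. We apply
this for three fixed independent directions $\xi$, recalling that $|b|\le N$ on
the disc. We conclude that $d_n$ converges to an affine function $d$ with
$|d(0)|+|\nabla d|\le cN$, where $c$ is absolute.

\smallskip\noindent
{\it Step 3: the cost in the limit.}
Choose smooth functions $\theta,\psi$ on $P$ with $\theta^2+\psi^2=1$, such
that $\theta=0$ for $|x|\le1$ and $\theta=1$ for $|x|\ge1+\lambda/2$. Put
$\phi=1-\theta$ and $\beta=\phi\,(b+d)$. We claim that
\begin{equation}
\label{cost}
\ms(\beta,\beta)-2\ms(b,\beta)\le c_\lambda\kappa(\nu).
\end{equation}
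The left-hand side equals
$$
\bigl\{\ms(\phi b,\phi b)-2\ms(b,\phi b)\bigr\}
-2\ms(\theta b,\phi d)+\ms(\phi d,\phi d).
$$
We have $[\theta b]\le c_\lambda N$, and $\phi d$ is supported in $B_2$ with
Lipschitz constant at most $c_\lambda N$. By (\ref{kernel}), the last two terms
are bounded by $c_\lambda\|M_\nu\|N^2$. For the first one we use a localization
identity of the type found in \cite{LY}. Expanding (\ref{kernel}), the
expression in braces equals
$$
-\ms(\psi b,\psi b)+\iint
\bigl(|\theta(x)-\theta(y)|^2+|\psi(x)-\psi(y)|^2\bigr)\,J(x-y)\,b(x)\cdot b(y).
$$
Here $\ms(\psi b,\psi b)\ge0$. The factor in parentheses is at most
$c_\lambda\min\{1,|x-y|^2\}$, and it vanishes unless $x$ or $y$ lies in $B_2$.
Since $|b(x)|\le N|x|^{1/2}$, the integral is at most $c_\lambda\|M_\nu\|N^2$.
This proves (\ref{cost}).

\smallskip\noindent
{\it Step 4: the competitors.}
By (\ref{inf}) there is $w\in H^1(\R^3\setminus P)$, with compact support in
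some $B_R$, $R\ge3$, whose jump is $\beta$ and for which
$\int Q(Ew)\le\ms(\beta,\beta)+\lambda$. Adding to $w$ a one-sided extension of
$\phi\,(d_n-d)$, we obtain $w_n\to w$ in $H^1(\R^3\setminus P)$, compactly
supported in $B_R$, with jump $\phi\,(b+d_n)$.
\par
Let $Z_n$ be the open cylinder with axis $\R\nu$, radius $1+\lambda$ and
$|x\cdot\nu|<h_n$, and let $W_n$ be its closed lateral boundary. Define
$u_n'=a_n^\pm+\tilde u_n$ in $Z_n\cap\{\pm x\cdot\nu>0\}$, and $u_n'=u_n$
outside $Z_n$. Take $\zeta\in C_c^\infty(B_{1+\lambda})$ with $0\le\zeta\le1$
and $\zeta=1$ on $B_1$. We set
$$
v_n=u_n'+\zeta\,(u-\tilde u_n)-w_n,\qquad
H_n=(K_n\setminus Z_n)\cup\{x\in P:1\le|x|\le1+\lambda\}\cup W_n .
$$
On $P\cap B_1$ the jump of $v_n$ is $d_n+b-\phi\,(b+d_n)=0$. The two
corrections have no jump outside $Z_n$. Hence $(v_n,H_n)$ is a competitor in
$B_R$. Since $K_n\cap B_1\subseteq Z_n$, the set $H_n$ is as stated.
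\par
By Step 1, $\int_{B_R}Q(Eu_n')\le\int_{B_R}Q(Eu_n)+o(1)$. In $B_{1+\lambda}$ we
have $Eu_n'=Eu+e_n$ with $e_n=E(\tilde u_n-u)\rightharpoonup0$. There the
strain of $u_n'+\zeta(u-\tilde u_n)$ is $Eu+(1-\zeta)e_n$, up to a term which
tends to $0$ in $L^2$. So this correction increases the energy by at most
$o(1)$, and the resulting strain still converges weakly to $Eu$ in $B_R$.
Subtracting $w_n$ and using Lemma \ref{recip}, we get
\begin{align*}
\limsup_n\int_{B_R}\bigl(Q(Ev_n)-Q(Eu_n)\bigr)
&\le\int Q(Ew)-2\int\sigma{:}Ew\\
&\le\ms(\beta,\beta)-2\ms(b,\beta)+\lambda .
\end{align*}
We conclude by (\ref{cost}). If $K_n\subseteq P$, the same proof works with
$h_n=0$ and $u_n'=u_n$, taking for $Z_n$ the disc $P\cap B_{1+\lambda}$ and
$W_n=\emptyset$.
\end{proof}

\section{THE STATIC CASE}
\label{static}

We first define $\as_\eps$. Let $\lambda=1/50$ and
$\eps_0=\min\{\eps,1/(10c_\lambda)\}$. Let $\us,\theta_0,C_0$ be given by
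Theorem \ref{core}, and choose $\mu\ge\max\{1,C_0/(\eps_0\theta_0)\}$. Put
$$
\Lambda={\rm diag}(1,1,\mu),\qquad\sur(K)=\hs^2(\Lambda K),\qquad
\varphi(\nu)=\sqrt{\nu_3^2+\mu^2|\nu'|^2}.
$$
For rectifiable $K$ we have $\sur(K)=\int_K\varphi(\nu)\,d\hs^2$, an
anisotropic surface energy of the kind considered in \cite{Gi}. On unit vectors
$\varphi\ge1$, and $\varphi(e_3)=1$. Theorem \ref{core} gives
\begin{equation}
\label{kappa}
\kappa(\nu)\le\eps_0\,\varphi(\nu)\qquad\mbox{for all }A\in\us\mbox{ and all
unit vectors }\nu .
\end{equation}
For $A\in\us$ define $\tilde A$ by
\begin{equation}
\label{stretch}
\tilde Ae{:}e=\mu^{-1}Q(\Lambda e\Lambda),
\end{equation}
and let $\as_\eps=\{\tilde A:A\in\us\}$. This set is open and non-empty.
\par
The substitution $u(x)=\Lambda\tilde u(\Lambda x)$, $K=\Lambda^{-1}\tilde K$
transforms the energy (\ref{griffith}) with tensor $\tilde A$ into
\begin{equation}
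\label{aniso}
\int Q(Eu)+\sur(K).
\end{equation}
It preserves $C^1$ surfaces, half-planes and horizontal planes. It therefore
suffices to prove the theorems for the energy (\ref{aniso}) with $A\in\us$,
{\it which we use from now on}. (The comparisons below take place in small
balls or in all of $\R^3$, so the distortion of balls is harmless.) The work of
the traction on the jump is unchanged by the substitution, while areas in $P$
are multiplied by $\varphi(\nu)$. So the claim of Theorem \ref{main2} becomes
$G\le\eps\varphi(\nu)$.
\par
Stable pairs for (\ref{aniso}) satisfy (\ref{stab}), since $\varphi(e_3)=1$.
They also satisfy the bound (i) of Proposition \ref{close}: add
$\partial B_r(x)$ to the crack and replace $u$ by $0$ in $B_r(x)$. By
(\ref{kappa}) and the choice of $\lambda$, the competitors of Proposition
\ref{close} satisfy
\begin{equation}
\label{total}
\begin{split}
\limsup_n\Bigl\{\int_{B_R}\bigl(Q(Ev_n)-Q(Eu_n)\bigr)
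&+\sur\bigl(H_n\setminus(K_n\setminus B_1)\bigr)\Bigr\}\\
&\le\Bigl(\frac1{10}+\lambda+\pi(2\lambda+\lambda^2)\Bigr)\varphi(\nu)
\le\frac{\varphi(\nu)}3 .
\end{split}
\end{equation}

\begin{proof}[Proof of Theorem \ref{main1}]
In both cases we argue by contradiction. We shall find rescalings $(u_n,K_n)$
of $(u,K)$ which satisfy (ii) and (iii) of Proposition \ref{close} and
\begin{equation}
\label{half}
\sur(K_n\cap B_1)\to\frac\pi2\,\varphi(\nu).
\end{equation}
Since $\pi/2>1/3$, (\ref{total}) then contradicts minimality.
\par
For (b), move the centres so that the edge of the limit half-plane passes
through $0$. Then (ii) and (iii) follow from Hausdorff convergence, and
(\ref{half}) follows from the convergence of the measures.
\par
For (a), suppose that $\hs^2(K\cap\Sigma)>0$ and
$\Sigma\setminus K\ne\emptyset$. Join a density point of $K\cap\Sigma$ to a
point of $\Sigma\setminus K$ by a path in $\Sigma$. For small $r$ the function
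$x\mapsto r^{-2}\hs^2(K\cap B_r(x))$ is continuous along the path. It is close
to $\pi$ at one end and vanishes at the other. Hence there are $r_n\to0$ and
$x_n\to x_0\in\Sigma$ for which it equals $\pi/2$. Let $\nu$ be normal to
$\Sigma$ at $x_0$. The rescalings at $(x_n,r_n)$ satisfy (ii) and (\ref{half}),
because $\Sigma$ is $C^1$. The projection of $K_n\cap B_1$ on $P$ along $\xi$
has area at most $\pi/(2\,\xi\cdot\nu)\le5\pi/9$, which gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
A straight front is smooth up to the crack faces away from the edge. By
homogeneity $|\nabla u|\le c\,d^{-1/2}$, where $d$ is the distance from the
edge. So a stable straight front is a flat field. Its jump is
$b(x)=k\,(\max\{-x\cdot p,0\})^{1/2}$ for some $k\in\R^3$, and
$|k|=[b]\le N(\nu)$.
\par
By Lemma \ref{recip}, the traction ahead of the front is $-M_\nu(D)b$. On
functions of $x\cdot p$ alone, $M_\nu(D)$ acts as $M_\nu(p)|D|$. Thus for $s>0$
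$$
\sigma(sp)\nu=\frac1\pi\int_0^\infty\frac{\sqrt y\,dy}{(s+y)^2}\ M_\nu(p)k
=\frac1{2\sqrt s}\,M_\nu(p)k .
$$
Therefore $G=\frac\pi4M_\nu(p)k\cdot k\le\kappa(\nu)\le\eps\varphi(\nu)$, by
(\ref{kappa}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
Each component of $K$ lies in a horizontal plane. If the conclusion fails,
there is a ball $U\Subset\Om$ centred at $x_0$ with $K\cap U\subseteq P$.
Inequality (\ref{stab}) still holds, since stacks are horizontal. The bound (i)
needs a different argument.
\par
Let $x\in P$ and $B_r(x)\Subset U$, and put $\Phi(r)=\int_{B_r(x)}Q(Eu)$. Let
$v$ minimize the elastic energy in $B_r(x)\setminus P$ with $v=u$ on
$\partial B_r(x)$. By minimality and orthogonality,
$\int_{B_r(x)}Q(Eu-Ev)\le\pi r^2$. Regularity of $v$ up to the flat
traction-free boundary gives $\Phi(sr)\le cs^3\Phi(r)+2\pi r^2$ for $0<s<1$. By
iteration $\Phi(r)\le Cr^2$, locally uniformly in $x$. Interior estimates
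extend this bound to balls with centre outside $P$.
\par
We can now repeat the proof of Theorem \ref{main1}(a) with $\Sigma=P\cap U$.
The competitors are horizontal, because $W_n=\emptyset$. So either
$\hs^2(K\cap U)=0$ or $K\supseteq P\cap U$, contrary to the assumption on
$x_0$.
\end{proof}

\section{THE QUASI-STATIC CASE}
\label{evol}

Irreversibility forbids closing the crack at a given time. However, the energy
balance allows us to close, at an earlier time, the part which is about to be
created. We keep the energy (\ref{aniso}) and denote by $\gs(t)$ its value
along the evolution. We write $(e,e')_A=\int_\Om Ae{:}e'$.

\begin{proof}[Proof of Theorem \ref{main3}]
Suppose that the evolution advances a regular front. Choose $t\in I$ at which
$g$ is differentiable in $H^1$ and the formula in (E3) holds. Let $\gamma$ be a
short compact arc of the $C^1$ curve $\{f=t\}$, and let $l$ be a Lipschitz
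constant of $f$ near $\gamma$. By (E2), the pair $(u(t),K(t))$ is stable.
\par
We claim that there are $R,r_0>0$ with the following property. For every
$x\in\gamma$ and $r<r_0$ there is a competitor $(v,H)$ in $B_{Rr}(x)$, with
$H\supseteq K(t)\setminus B_r(x)$, whose total energy is at most $\gs(t)-r^2$.
If not, the property fails with $R=n$ at some $x_n\in\gamma$ and $r_n<n^{-2}$.
Along a subsequence, the rescalings of $K(t)$ at $(x_n,r_n)$ converge to a
half-plane and satisfy (ii), (iii) and (\ref{half}). Apply Proposition
\ref{close}, and replace $H_n$ by $H_n\cup(K_n\setminus B_1)$. By
(\ref{total}), the rescaled energy decreases by at least
$(\frac\pi2-\frac13)\varphi(\nu)-o(1)>1$, and the change takes place in a fixed
ball. This contradiction proves the claim.
\par
For small $r$ choose points $x_i\in\gamma$, in number between $c/r$ and $C/r$,
such that the balls $B_{Rr}(x_i)$ are disjoint. Performing the modification in
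all of them, we obtain $(v,H)$ with the same boundary values and
$$
\int_\Om Q(Ev)+\sur(H)\le\gs(t)-cr,\qquad\|Ev-Eu(t)\|_2^2\le Cr .
$$
The second estimate holds because both elastic energies are $O(r^2)$ in each
ball.
\par
Let $s=t-2lr$. Then $K(s)$ does not meet the balls $B_r(x_i)$, so
$K(s)\subseteq H$ by (E1). We can therefore test (E2) at time $s$ with
$(v+g(s)-g(t),H)$. Since $g(t)-g(s)=(t-s)\dot g(t)+o(r)$ in $H^1$, we obtain
$$
\gs(s)\le\gs(t)-cr-2(t-s)\,(Eu(t),E\dot g(t))_A+o(r).
$$
On the other hand (E3) gives
$$
\gs(s)=\gs(t)-2(t-s)\,(Eu(t),E\dot g(t))_A+o(r).
$$
These two relations are incompatible for small $r$.
\end{proof}

\end{document}
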